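\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\IA}{\operatorname{IA}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\mathcal C}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
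\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}

\title{On superrigidity for $\Aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a superrigidity theorem for complex representations, of arbitrary finite dimension, of finite index subgroups of $\Aut(F_{n+3})$ with $n\geqslant 6$. Restrict such a representation to $\Aut(F_n)$ and consider its Zariski closure. Every simple quotient in which a transvection has infinite order is a projective linear group, and the homomorphism to it is the action on a piece of the homology of a finite cover of the rose.

We also show that if Nielsen transvections act unipotently in a representation of $\SAut(F_{n+3})$, then so does the Torelli group $\IA_n$.
\end{abstract}

\section{Introduction}

Two theorems govern the representations of $\SL_n(\Z)$ for $n\geqslant 3$. Kazhdan's property~(T) concerns the unitary ones. Superrigidity \cite{BMS,Mar} concerns the finite-dimensional ones, and says that they are virtually algebraic. The first theorem has an analogue for $\Aut(F_n)$: property~(T) was proved for $n=5$ by Kaluba, Nowak and Ozawa \cite{KNO}, for $n\geqslant6$ by Kaluba, Kielak and Nowak \cite{KKN}, and for $n=4$ by Nitsche \cite{Nit}. This paper is about the second.

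Superrigidity for $\Aut(F_n)$ cannot say that everything comes from $\SL_n(\Z)$. If $R$ is a characteristic subgroup of finite index in $F_n$, then $\Aut(F_n)$ acts on $H_1(R;\C)$, and Grunewald and Lubotzky \cite{GL} obtained many arithmetic virtual quotients from these actions. The actions on nilpotent quotients of $R$ give further representations, which are not semisimple; see also \cite{TW}. A superrigidity theorem should therefore say that the homology of finite covers accounts for all representations, up to finite index and unipotent radicals.

The published classification results require the dimension to be small compared with $n$. Potapchik and Rapinchuk \cite{PR} treat $\Aut(F_n)$ in dimensions up to $2n-2$, and Kielak \cite{Kie} treats $\operatorname{Out}(F_n)$ in dimensions below $\binom{n+1}2$. The recent rigidity theorems of \cite{CDM} also take $n$ large in terms of the target group. In arbitrary dimension, the main result is the non-linearity theorem of Formanek and Procesi \cite{FP}, which shows that certain free subgroups always have virtually solvable image. We refer to \cite{Lub} for a survey.

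\medskip
We regard $\Aut(F_n)$ as the subgroup of $\Aut(F_{n+3})$ that preserves $F_n$ and fixes the last three generators. A \emph{transvection subgroup} of $\Aut(F_n)$ is a subgroup of the form
\[
\{\,x\mapsto xw \mid w\in\langle y,z\rangle\,\},
\]
where $x,y,z$ are distinct members of some basis of $F_n$ and the members other than $x$ are fixed. When a homomorphism is defined only on a subgroup of finite index, the image of a subgroup means the image of its intersection with the domain.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geqslant 6$, let $\Gamma$ have finite index in $\Aut(F_{n+3})$, and let $\pi\colon\Gamma\to\GL_N(\C)$ be any homomorphism. Let $\bL$ be the identity component of the Zariski closure of $\pi(\Gamma\cap\Aut(F_n))$. There are a characteristic subgroup $R\leqslant F_n$ and a subgroup $\Lambda\leqslant\Gamma\cap\Aut(F_n)$, both of finite index, with the following property.

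Let $q\colon\bL\to\bG$ be a morphism onto a simple adjoint group in which some transvection subgroup has infinite image. Then there are a composition factor $W$ of the $\Lambda$-module $H_1(R;\C)$ and an isomorphism $\bG\cong\PGL(W)$ that identifies $q\circ\pi|_\Lambda$ with the projective action of $\Lambda$ on $W$.

If some transvection subgroup has infinite image under $\pi$, then such a quotient $q$ exists.
\end{theorem}

There is no restriction on $N$ or on the index of $\Gamma$. Conversely, every composition factor of every $H_1(R;\C)$ occurs in the restriction of some $\pi$: extend $F_n\to F_n/R$ by killing the three new generators, and take the homology of the kernel. When transvections are unipotent, the conclusion is simpler.

\begin{theorem}\label{torelli}
Let $n\geqslant4$, and let $\pi\colon\SAut(F_{n+3})\to\GL_N(\C)$ send a Nielsen transvection to a unipotent matrix. Then $\pi(\IA_n)$ is unipotent. Equivalently, every composition factor of $\pi|_{\SAut(F_n)}$ factors through $\SL_n(\Z)$.
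\end{theorem}

Theorem~\ref{main} falls short of the full analogue of Margulis's theorem in two respects. It describes $\pi$ only after restriction to a rank that is smaller by three. It also does not determine the quotients in which all transvection subgroups have finite image. We do not know how to remove either restriction; see Remark~\ref{limits}.

\smallskip
Like the proofs for $\SL_n(\Z)$ in \cite{BMS,Ste}, ours works with logarithms of transvections. There are three steps.

First, we consider transvections in which an extra generator is multiplied by a word in $F_n$. Their logarithms transform like the homology of a cover. Next, we consider transvections in which a generator of $F_n$ is multiplied by a word in the extra generators. These do not generate a nilpotent group in any evident way, but their logarithms obey the rules of Fox calculus, and so transform like the cohomology of the cover. Finally, we recover the transvections of $F_n$ from commutators of these two kinds.

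The last step would be immediate if an extra generator lay in $R$, which is the redundancy hypothesis of \cite{GL}. We cannot arrange this. Instead, we show that over $\C$ a \emph{pair} of generators can always play the role of a redundant one (Lemma~\ref{full}).

Theorem~\ref{main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:app} we prove Theorem~\ref{torelli}, and we combine Theorem~\ref{main} with property~(T) to decompose arbitrary representations.

\section{Homological representations}\label{sec:hom}

Let $A$ be free on $a_1,\dots,a_n$, let $R_A$ be a characteristic subgroup of finite index, and put $H=A/R_A$. A \emph{cocycle} with values in a left module is a map $\xi$ with $\xi(gg')=\xi(g)+g\xi(g')$. On a free group, a cocycle can be prescribed arbitrarily on a basis.

\paragraph{The module of chains}
Let $\Ch=\C[H]^n$, and let $d\colon A\to\Ch$ be the cocycle that sends $a_i$ to the $i$th basis vector. Thus $\Ch$ is the space of $1$-chains of the Cayley graph of $H$, and the coordinates of $d$ are the Fox derivatives modulo $R_A$. The group $\Aut(A)$ acts on $\C[H]$, and it acts on $\Ch$ by
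\[
\gamma\big(g\,d(w)\big)=\gamma(g)\,d(\gamma(w)).
\]
The map $d|_{R_A}$ identifies $H_1(R_A;\C)$ equivariantly with the space of cycles. Automorphisms that are trivial on $H$ act $H$-linearly on $\Ch$, and trivially on $\Ch/H_1(R_A;\C)$.

\begin{dfn}
A finite-dimensional $\Aut(A)$-module is \emph{homological} if each of its composition factors is a subquotient of $\Ch^{\otimes k}\otimes(\Ch^*)^{\otimes l}$ for some $k,l\geqslant0$.
\end{dfn}

This class is closed under submodules, quotients, extensions and tensor products. It contains $H_1(R_A;\C)$. It also contains the space of cocycles $Z^1(A;\C[H])$ with the action $(\gamma\xi)(w)=\gamma(\xi(\gamma^{-1}w))$, because
\[
Z^1(A;\C[H])=\Hom_H(\Ch,\C[H])\cong\Ch^*.
\]

\paragraph{Pairs of generators}
The next lemma is closely related to Gasch\"utz's description of the relation module \cite{Gas}.

\begin{lem}\label{full}
Let $P$ be free on $b_1,b_2$, let $R_P$ be a characteristic subgroup of finite index, and put $K=P/R_P$. Let $\partial\colon P\to\C[K]$ be the cocycle with $\partial b_1=1$ and $\partial b_2=0$. Then the elements $\beta(\partial u)$, with $u\in R_P$ and $\beta\in\Aut(P)$, span $\C[K]$.
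\end{lem}

\begin{proof}
Let $J$ be their span. Since $\partial(gug^{-1})=g\,\partial u$ for $u\in R_P$, the space $J$ is a left ideal. It is invariant under inner automorphisms, so it is two-sided. Exchanging $b_1$ and $b_2$ shows that $J$ contains both Fox derivatives of every $u\in R_P$.

Suppose that $J$ is proper, and let $Y=\C[K]/J$. Every cocycle $P\to Y$ vanishes on $R_P$. It therefore factors through the finite group $K$, and so is a coboundary. But the cocycles form a space of dimension $2\dim Y$, and the coboundaries a space of dimension at most $\dim Y$. This is a contradiction.
\end{proof}

\section{Logarithms of transvections}\label{sec:log}

\paragraph{The setting}
Let $n\geqslant 4$, and let $F$ be free on $a_1,\dots,a_n,b_1,b_2,c$. Put $A=\langle a_1,\dots,a_n\rangle$ and $P=\langle b_1,b_2\rangle$. Automorphisms of a subgroup generated by part of the basis are extended by the identity on the rest of the basis. Throughout this section,
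\[
\pi\colon\Aut(F)\to\GL(V)
\]
is a finite-dimensional complex representation. The group $\Aut(F)$ acts on $\End(V)$ by conjugation.

For a basis element $x$ and a word $w$ in the other basis elements, let
\[
\rho_x(w)\colon x\mapsto xw,\qquad \lambda_x(w)\colon x\mapsto w^{-1}x .
\]
Both are homomorphisms in $w$, and they are conjugate under the inversion of $x$. If $\gamma$ is an automorphism of the subgroup generated by the other basis elements, then
\begin{equation}\label{conj}
\gamma\lambda_x(w)\gamma^{-1}=\lambda_x(\gamma(w)).
\end{equation}
For $g\in A$, let $\iota(g)\in\Aut(A)$ be the automorphism $a\mapsto gag^{-1}$.

\paragraph{Unipotence}
The following lemma is a variant of the theorem of Formanek and Procesi \cite{FP}. Its proof adapts the translation length arguments of Gersten \cite{Ger} and Bridson \cite{Bri}.

\begin{lem}\label{unip}
Let $B$ be generated by a subset of the basis that omits at least three elements $x,y,z$. Then $\pi(\lambda_x(B))$ is virtually unipotent. So is $\pi(\iota(A))$.
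\end{lem}

\begin{proof}
Fix $w\in B$. The automorphisms $\rho_x(w),\rho_y(w),\rho_z(w)$ commute. The product of any non-empty subset of them is conjugate to $\rho_x(w)$. For instance, the product of all three fixes $yx^{-1}$ and $zx^{-1}$, and sends $x$ to $xw$.

Triangularise their images simultaneously, and choose an absolute value on a finitely generated field containing the diagonal entries. Let $t_x,t_y,t_z$ be the real vectors formed by the logarithms of the absolute values of these entries. All seven non-empty sums of the three vectors have the same Euclidean length $\ell$. Hence
\[
\ell^2=|t_x+t_y+t_z|^2=\sum_{\text{pairs}}|t+t'|^2-\sum|t|^2=3\ell^2-3\ell^2=0.
\]
An element of a finitely generated field that has absolute value $1$ for every absolute value is a root of unity \cite[Lemma~4.1]{Tit}. So the eigenvalues of $\pi(\rho_x(w))$ and of $\pi(\lambda_x(w))$ are roots of unity.

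Now let $g\in A$, and let $I_g$ be the inner automorphism of $F$ defined by $g$. For $x\in\{b_1,b_2,c\}$ we have $I_x^{-1}\rho_x(g)I_x=I_g\rho_x(g)$. Moreover,
\[
\iota(g)=I_g\prod_{x\in\{b_1,b_2,c\}}\lambda_x(g)\rho_x(g),
\]
and the seven factors commute. By the first part, the eigenvalues of $\pi(I_g)$, and then those of $\pi(\iota(g))$, are roots of unity.

The finitely generated group $\pi(\Aut(F))$ is defined over a finitely generated field. Only finitely many roots of unity have degree at most $\dim V$ over such a field. So each of the two groups in the statement has finitely many traces on each of its composition factors in $V$. By Burnside's theorem it has finite image on each of them, and the claim follows.
\end{proof}

We now fix a characteristic subgroup $R\leqslant F$ of finite index such that
\begin{equation}\label{level}
\lambda_{a_1}\big(R\cap\langle a_2,a_3,b_1,b_2\rangle\big),\qquad \lambda_{b_1}(R\cap A),\qquad \iota(R\cap A)
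\end{equation}
all have unipotent image. Such an $R$ exists by Lemma~\ref{unip}, since $F$ retracts onto each of its free factors. The intersection of $R$ with a free factor is characteristic in that factor. The first two groups in \eqref{level} still have unipotent image after we permute or invert basis elements.

We use the notation of Section~\ref{sec:hom} with $R_A=R\cap A$. Whenever $\pi(\lambda_x(w))$ is unipotent, we write
\[
X_x(w)=\log\pi(\lambda_x(w)).
\]

Let $\fh\subseteq\End(V)$ be the sum of all homological $\Aut(A)$-submodules. It is itself homological. It is an associative subalgebra, since the image of $\fh\otimes\fh$ under multiplication is homological. It is invariant under $\Aut(P)$, since $\Aut(P)$ commutes with $\Aut(A)$.

\paragraph{Transvections between $A$ and $P$}

\begin{lem}\label{col}
We have $X_{b_1}(v)\in\fh$ for every $v\in R\cap A$.
\end{lem}

\begin{proof}
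Let $\mathfrak n$ be the Lie algebra of the Zariski closure of $\pi(\lambda_{b_1}(R\cap A))$. It is nilpotent, and by \eqref{conj} it is $\Aut(A)$-invariant. Its abelianisation is an equivariant quotient of $H_1(R\cap A;\C)$. Its other lower central quotients are quotients of tensor powers of the abelianisation. So $\mathfrak n$ is homological.
\end{proof}

\begin{lem}\label{row}
We have $X_{a_1}(u)\in\fh$ for every $u\in R\cap P$.
\end{lem}

\begin{proof}
The $2n$ automorphisms $\lambda_{a_i}(u)$ and $\rho_{a_i}(u)$ commute and have unipotent images. Let $e_i$ and $e_i'$ be the respective logarithms. The product $\kappa$ of all these automorphisms sends each $a\in A$ to $u^{-1}au$, so it commutes with $\Aut(A)$. Hence
\[
e_0=\log\pi(\kappa)=\sum_i(e_i+e_i')
\]
is fixed by $\Aut(A)$.

The group $\Aut(A)$ is generated by the permutations of the basis, the inversion $\varepsilon$ of $a_1$, and the transvection $\alpha\colon a_2\mapsto a_2a_1$. Evaluating on the basis gives
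\begin{align*}
\iota(a_i)^{-1}\lambda_{a_i}(u)\,\iota(a_i)&=\kappa\,\rho_{a_i}(u)^{-1},\\
\varepsilon\,\lambda_{a_1}(u)\,\varepsilon^{-1}&=\rho_{a_1}(u),\\
\alpha\,\lambda_{a_1}(u)\,\alpha^{-1}&=\lambda_{a_1}(u)\rho_{a_2}(u).
\end{align*}
Both $\varepsilon$ and $\alpha$ commute with $\lambda_{a_i}(u)$ for $i\neq1$.

Let $A$ act on $\End(V)$ through $\iota$. The factors on each right-hand side above commute, so we may take logarithms. Modulo $\C e_0$ we obtain $e_i'=-a_i^{-1}e_i$, and
\begin{equation}\label{fox}
\varepsilon e_1=-a_1^{-1}e_1,\qquad \alpha e_1=e_1-a_2^{-1}e_2,\qquad \varepsilon e_i=\alpha e_i=e_i\quad(i\neq1).
\end{equation}
Since $\Aut(A)$ normalises $\iota(A)$, the span of $e_0$ and the elements $ge_i$ with $g\in A$ is $\Aut(A)$-invariant. Let $M$ be its quotient by $\C e_0$. It suffices to prove that $M$ is homological.

Let $I$ be the augmentation ideal of $\C[R\cap A]$, and put $M_0=M/IM$. By the choice of $R$, we have $I^jM=0$ for large $j$. Each $I^jM/I^{j+1}M$ is an equivariant quotient of $H_1(R\cap A;\C)^{\otimes j}\otimes M_0$. So it suffices to treat $M_0$, which is a $\C[H]$-module generated by the $e_i$.

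Let $*$ be the linear anti-involution of $\C[H]$ that inverts group elements. Define
\[
\Theta\colon Z^1(A;\C[H])\to M_0,\qquad \Theta(\xi)=\sum_i\xi(a_i)^*e_i .
\]
This map is onto, and we claim that it is equivariant. For $\gamma\in\Aut(A)$ and $\eta=\gamma\xi$ we have
\[
\gamma\,\Theta(\xi)=\sum_i\eta(\gamma a_i)^*\,\gamma e_i ,
\]
and we must show that this equals $\Theta(\eta)$. This is clear for permutations. For $\varepsilon$, formula \eqref{fox} gives
\[
\big(-a_1^{-1}\eta(a_1)\big)^*\big(-a_1^{-1}e_1\big)=\eta(a_1)^*e_1 .
\]
For $\alpha$ it gives
\[
\eta(a_1)^*\big(e_1-a_2^{-1}e_2\big)+\big(\eta(a_2)+a_2\eta(a_1)\big)^*e_2=\eta(a_1)^*e_1+\eta(a_2)^*e_2 .
\]
The remaining summands do not change. So $M_0$ is a quotient of a homological module.
\end{proof}

\paragraph{Passing through a pair of generators}

\begin{lem}\label{through}
Let $x$ be a basis element, and let $P'=\langle b,b'\rangle$ and $Q$ be generated by disjoint pairs of basis elements other than $x$. Let $\fk\subseteq\End(V)$ be an $\Aut(P')$-invariant Lie subalgebra that contains $X_x(u)$ and $X_b(v)$ for all $u\in R\cap P'$ and $v\in R\cap Q$. Then
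\[
X_x(v)\in[\fk,\fk]\qquad\text{for all } v\in R\cap Q.
\]
\end{lem}

\begin{proof}
Let $D_0$ be the subgroup generated by the $P'$-conjugates of $R\cap Q$, and put $D=D_0\,(R\cap P')$. The group $D$ is normalised by $P'$ and preserved by $\Aut(P')$. It lies in $R\cap\langle P',Q\rangle$, so $\pi(\lambda_x(D))$ is unipotent.

Let $\fd$ be the Lie algebra of the Zariski closure of $\pi(\lambda_x(D))$, and put $\bar\fd=\fd/[\fd,\fd]$. The map $X_x$ induces a homomorphism $\bar X\colon D\to\bar\fd$ whose image spans $\bar\fd$. Put $K=P'/(R\cap P')$. For $v\in R\cap Q$ and $g\in P'$, the element $\bar X(gvg^{-1})$ depends only on the image of $g$ in $K$. Extending linearly, we obtain a map $\C[K]\to\bar\fd$, which we write as $m\mapsto m\cdot v$.

Fix $v\in R\cap Q$, and let $\theta=\lambda_b(v^{-1})$, so that $\theta(b)=vb$. For $g\in P'$ we have $\theta(g)g^{-1}\in D_0$. The class of this element in the abelianisation of $D_0$ is a cocycle in $g$, with value $v$ at $b$ and value $0$ at $b'$. With $\partial$ as in Lemma~\ref{full}, it follows that
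\[
\bar X(\theta(u))-\bar X(u)=\partial u\cdot v\qquad(u\in R\cap P').
\]
On the other hand, \eqref{conj} gives
\[
X_x(\theta(u))-X_x(u)=\big(\exp(\operatorname{ad}X_b(v^{-1}))-1\big)X_x(u)\in[\fk,\fk].
\]

Let $Y$ be the image of $\fd\cap[\fk,\fk]$ in $\bar\fd$. We have shown that $\partial u\cdot v\in Y$. The space $Y$ is invariant under every $\beta\in\Aut(P')$, and $\beta$ sends $m\cdot v$ to $\beta(m)\cdot v$. By Lemma~\ref{full}, $Y$ contains $\bar X(gvg^{-1})$ for all $g\in P'$ and all $v\in R\cap Q$.

These elements, together with $\bar X(R\cap P')$, span $\bar\fd$. So the subalgebra $\fd\cap\fk$ maps onto $\bar\fd$. Since $\fd$ is nilpotent, this forces $\fd\subseteq\fk$. In particular $[\fd,\fd]\subseteq[\fk,\fk]$, and so $\bar X(v)\in Y$ implies $X_x(v)\in[\fk,\fk]$.
\end{proof}

Let $\fe\subseteq\End(V)$ be the Lie algebra generated by the $\Aut(A)$-conjugates of the elements $X_{a_1}(v)$ with $v\in R\cap\langle a_2,a_3\rangle$.

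\begin{prop}\label{key}
The $\Aut(A)$-module $\fe$ is homological. If $n\geqslant5$, then $\fe=[\fe,\fe]$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{through} with $x=a_1$ and $Q=\langle a_2,a_3\rangle$. For the first claim take $P'=P$ and $\fk=\fh$; the hypotheses hold by Lemmas~\ref{col} and~\ref{row}. For the second take $P'=\langle a_4,a_5\rangle$ and $\fk=\fe$.
\end{proof}

\section{Proving superrigidity}\label{sec:proof}

In this section $n\geqslant6$. Proposition~\ref{key} will show that the quotients in Theorem~\ref{main} are quotients of the Zariski closure of the action on $\Ch$. We first identify those quotients. For redundant presentations, stronger results are proved in \cite{GL}.

\subsection{The action on chains}

For an $H$-linear map $\varphi\colon\Ch\to\C[H]$ and $v\in\Ch$, define the $H$-linear operator
\[
T(\varphi,v)\colon z\mapsto\varphi(z)\,v .
\]
Let $\varphi_x$ be the coordinate corresponding to a basis element $x$ of $A$. If $w\in R_A$ does not involve $x$, then $\lambda_x(w^{-1})$ acts on $\Ch$ as $1+T(\varphi_x,d(w))$, and the second summand has square zero.

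Let $\fs\subseteq\End_H(\Ch)$ be the Lie algebra generated by the $\Aut(A)$-conjugates of the operators $T(\varphi_{a_1},d(w))$ with $w\in R_A\cap\langle a_2,a_3\rangle$.

\begin{lem}\label{rankone}
The Lie algebra $\fs$ is generated by operators $\tau$ with the following properties:
\begin{enumerate}
\item $\tau^2=0$, and the image of $\tau$ is zero or an irreducible $H$-module;
\item $\tau=\sum_j\sigma_j\sigma_j'$, where $\sigma_j,\sigma'_j\in\fs$ have square zero and $\sigma_j'\sigma_j=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a two-element subset $p$ of the basis of $A$ a \emph{pair}, and let $H_p$ be the image of $\langle p\rangle$ in $H$. Let $Z(p)$ be the span of $d(R_A\cap\langle p\rangle)$. Let $\Phi(p)$ be the set of maps $\beta\circ\varphi_x\circ\beta^{-1}$ with $x\in p$ and $\beta\in\Aut(\langle p\rangle)$. By Lemma~\ref{full},
\begin{equation}\label{span}
\operatorname{span}\{\psi(u)\mid\psi\in\Phi(p),\ u\in Z(p)\}=\C[H_p].
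\end{equation}
If $p$ and $p'$ are disjoint, then every member of $\Phi(p)$ vanishes on $Z(p')$. For such pairs put
\[
J(p,p')=\{m\in\C[H]\mid T(\varphi,mv)\in\fs\text{ for all }\varphi\in\Phi(p),\ v\in Z(p')\}.
\]
By the definition of $\fs$, this subspace contains $1$.

Let $p,p',p''$ be pairwise disjoint. Take $\varphi\in\Phi(p)$, $\psi\in\Phi(p'')$, $u\in Z(p'')$ and $v\in Z(p')$. For $m,m'\in\C[H]$ we have
\begin{equation}\label{prod}
\begin{aligned}
T(\psi,m'v)\,T(\varphi,mu)&=T(\varphi,m\,\psi(u)\,m'v),\\
T(\varphi,mu)\,T(\psi,m'v)&=0.
\end{aligned}
\end{equation}
The first product is therefore a commutator, and \eqref{span} gives
\begin{equation}\label{chain}
J(p,p'')\cdot\C[H_{p''}]\cdot J(p'',p')\subseteq J(p,p').
\end{equation}

We claim that $x^{\pm1}\in J(p,p')$ for every basis element $x$. If $x\notin p\cup p'$, use \eqref{chain} with a pair $p''$ containing $x$; one exists because $n\geqslant6$. Otherwise choose any $p''$ disjoint from $p$ and $p'$. By the case just treated, $x^{\pm1}$ lies in $J(p'',p')$ if $x\in p$, and in $J(p,p'')$ if $x\in p'$. In both cases \eqref{chain} proves the claim.

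Induction on word length, using \eqref{chain} for all pairs at once, now shows that $J(p,p')=\C[H]$.

The algebra $\C[H]$ is spanned by elements $m$ for which $\C[H]m$ is a minimal left ideal. For such $m$, the operator $T(\varphi,mv)$ satisfies (1). It satisfies (2) by \eqref{prod} with $m'=1$, once we write $1=\sum_j\psi_j(u_j)$ using \eqref{span}. These operators and their $\Aut(A)$-conjugates generate $\fs$, and conjugation preserves both properties.
\end{proof}

We use the following theorem of Guillemin, Quillen and Sternberg \cite{GQS}: \emph{an irreducible complex Lie subalgebra of $\mathfrak{gl}(W)$, $\dim W\geqslant 2$, that contains an operator of rank one is $\mathfrak{sl}(W)$ or $\mathfrak{sp}(W)$, possibly with the scalars added.}

\begin{prop}\label{ident}
Let $\Lambda\leqslant\Aut(A)$ be a subgroup of finite index that acts trivially on $H$ and has connected Zariski closure $\bS$ in $\GL(\Ch)$. Let $f\colon\bS\to\bG$ be a morphism onto a simple adjoint group, with $df(\fs)\neq0$. Then $\bG\cong\PGL(W)$ for a composition factor $W$ of the $\Lambda$-module $H_1(R_A;\C)$, and $f$ is the projective action on $W$.
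\end{prop}

\begin{proof}
Note that $\fs\subseteq\Lie\bS$, because each of the transvections defining $\fs$ has a power in $\Lambda$.

The group $\bS$ commutes with $H$, so it acts faithfully on $\bigoplus_U\Hom_H(U,\Ch)$, where $U$ runs over the irreducible $H$-modules. On this space each operator $\tau$ of Lemma~\ref{rankone} has rank at most one. Let $W_1,\dots,W_r$ be the factors of a composition series of this space, and let $\fp$ be the image of $\Lie\bS$ in $\bigoplus_i\mathfrak{gl}(W_i)$. The kernel of $\Lie\bS\to\fp$ is a nilpotent ideal, so $df$ factors through $\fp$.

Choose $\tau$ with $df(\tau)\neq0$. It acts with rank one on exactly one factor $W=W_i$, and as zero on the others. Since $\tau$ is nilpotent, the theorem quoted above shows that the ideal of $\fp$ generated by $\tau$ is $\fk=\mathfrak{sl}(W)$ or $\fk=\mathfrak{sp}(W)$, acting as zero on the other factors.

By property (2), there are $\sigma,\sigma'\in\fs$ of square zero such that, on $W$, we have $\sigma\sigma'\neq0$ and $\sigma'\sigma=0$. Both act on $W$ through $\fk$. In $\mathfrak{sp}(W)$, however, $\sigma'\sigma$ is the adjoint of $\sigma\sigma'$. Hence $\fk=\mathfrak{sl}(W)$.

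The map $df\colon\fk\to\Lie\bG$ is non-zero, and its image is an ideal. So it is an $\bS$-equivariant isomorphism. Since $\bG$ is adjoint, this identifies $f$ with the action $\bS\to\PGL(W)$. Finally, $\Lambda$ acts non-trivially on $W$ and trivially on $\Ch/H_1(R_A;\C)$, so $W$ is a composition factor of $H_1(R_A;\C)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Identify $F_{n+3}$ with $F$ and $F_n$ with $A$. Replace $\Gamma$ by its normal core, which does not change $\bL$. Let $\tilde\pi$ be the representation of $\Aut(F)$ induced from $\pi$, so that $\pi$ is a direct summand of $\tilde\pi|_\Gamma$.

Apply Section~\ref{sec:log} to $\tilde\pi$, obtaining $R$ and $\fe$. The subgroup called $R$ in the theorem will be $R_A=R\cap A$. Choose $\Lambda\leqslant\Gamma\cap\Aut(A)$ of finite index such that $\pi(\Lambda)\subseteq\bL$, the action of $\Lambda$ on $H$ is trivial, and the Zariski closure $\bS$ of $\Lambda$ in $\GL(\Ch)$ is connected.Each generator of $\fe$ is proportional to the logarithm of a unipotent element of $\tilde\pi(\Lambda)$. Restricting to the summand $\pi$, we therefore obtain a subalgebra $\fe_\pi\subseteq\Lie\bL$. It is $\Lambda$-invariant, and $\pi(\Lambda)$ is Zariski dense in $\bL$, so $\fe_\pi$ is an ideal.

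The transvection subgroups are the conjugates of $\lambda_{a_1}(\langle a_2,a_3\rangle)$ in $\Aut(A)$. The finite index subgroup $\lambda_{a_1}(R\cap\langle a_2,a_3\rangle)$ and its conjugates act unipotently. Hence, for a quotient $q$ of $\bL$, some transvection subgroup has infinite image if and only if $dq(\fe_\pi)\neq0$.

Now let $q\colon\bL\to\bG$ be as in the theorem, and put $\fg=\Lie\bG$. Then $dq(\fe_\pi)=\fg$, and $\fg$ is an irreducible $\Lambda$-module. By Proposition~\ref{key}, it is a subquotient of some $\Ch^{\otimes k}\otimes(\Ch^*)^{\otimes l}$. Every $\Lambda$-invariant subspace of this tensor product is $\bS$-invariant. So the action of $\Lambda$ on $\fg$ extends to a morphism $f\colon\bS\to\GL(\fg)$.

The image of $f$ is the Zariski closure of the image of $\Lambda$, which is $\operatorname{Ad}\bG\cong\bG$. Thus $q\circ\pi|_\Lambda$ is the action on $\Ch$ followed by $f$. Some transvection subgroup has infinite image in $\bG$, so $df(\fs)\neq0$. Proposition~\ref{ident} now gives the first assertion.

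For the last assertion, suppose that some transvection subgroup has infinite image under $\pi$. Then $\fe_\pi\neq0$. By Proposition~\ref{key} it is perfect, so it does not lie in the solvable radical of $\Lie\bL$. It therefore has non-zero image in some simple adjoint quotient of $\bL$. \qed

\section{Applications}\label{sec:app}

\subsection{Arbitrary representations}

\begin{cor}\label{tensor}
Let $n$, $\Gamma$, $\pi$ and $R$ be as in Theorem~\ref{main}. There is a subgroup $\Lambda\leqslant\Gamma\cap\Aut(F_n)$ of finite index such that every composition factor of $\pi|_\Lambda$ has the form $U_1\otimes U_2$, where
\begin{enumerate}
\item $U_1$ is a subquotient of a tensor power of $H_1(R;\C)$;
\item every transvection subgroup has finite image in $\GL(U_2)$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{KKN}, the group $\Aut(F_n)$ has property~(T), so its finite index subgroups have finite abelianisation. Hence the reductive quotient of $\bL$ is semisimple. Write its simply connected cover as a product of simple groups $\tilde\bG_j$.

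Let $J$ be the set of indices $j$ for which some transvection subgroup has infinite image in the adjoint form of $\tilde\bG_j$. Take $\Lambda$ from Theorem~\ref{main}. For $j\in J$ we have $\tilde\bG_j\cong\SL(W_j)$, with $W_j$ a composition factor of $H_1(R;\C)$. After shrinking $\Lambda$, we may assume that it acts on each $W_j$ with determinant $1$.

A composition factor $U$ of $\pi|_\Lambda$ is an irreducible $\bL$-module. It therefore splits as $U_1\otimes U_2$, where $U_1$ is a module for the factors indexed by $J$ and $U_2$ is a module for the others. Every irreducible representation of $\SL(W_j)$ occurs in a tensor power of $W_j$. So the homomorphism $\Lambda\to\prod_{j\in J}\SL(W_j)$ makes $U_1$ a $\Lambda$-module satisfying (1).

By Theorem~\ref{main}, this action on $U_1$ agrees projectively with the one induced by $\pi$. Hence there is a unique linear action of $\Lambda$ on $U_2$ for which $U=U_1\otimes U_2$ as $\Lambda$-modules. By the definition of $J$, transvection subgroups have finite image in $\PGL(U_2)$. The determinant of the action on $U_2$ has finite image, and (2) follows.
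\end{proof}

\subsection{The Torelli group}

\begin{proof}[Proof of Theorem~\ref{torelli}]
All Nielsen transvections and their inverses are conjugate in $\SAut(F)$. They therefore remain unipotent when $\pi$ is replaced by the induced representation of $\Aut(F)$, and we make this replacement.

Each $\iota(a_i)$ is a product of commuting Nielsen transvections and their inverses. So the images of $\lambda_{a_1}(\langle a_2,a_3,b_1,b_2\rangle)$, $\lambda_{b_1}(A)$ and $\iota(A)$ are generated by unipotent elements, and their Zariski closures are connected. By Lemma~\ref{unip} these images are unipotent. Hence we may take $R=F$ in \eqref{level}.

Now $\Ch=H_1(A;\C)$, so $\IA_n$ acts unipotently on $\fh$. By Proposition~\ref{key}, the algebra $\fh$ contains the logarithms of all Nielsen transvections of $A$. It therefore contains $\pi(\SAut(A))$.

Let $U$ be a composition factor of $\pi|_{\SAut(A)}$. By Burnside's theorem, $\End(U)$ is a quotient of the span of $\pi(\SAut(A))$. So $\IA_n$ acts unipotently on $\End(U)$. Its Zariski closure in $\GL(U)$ is normal in an irreducible group, and is therefore reductive. It follows that $\IA_n$ acts on $U$ by scalars.

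By Magnus's theorem \cite{Mag}, $\IA_n$ is generated by the $\Aut(A)$-conjugates of $\lambda_{a_1}(a_2)\rho_{a_1}(a_2)$. Each of these is a product of two commuting elements with unipotent image. So the scalars are all equal to $1$.
\end{proof}

\begin{rmk}\label{limits}
We end with the two restrictions in Theorem~\ref{main}.

The extra generators cannot be dispensed with in every rank. A finite index subgroup of $\Aut(F_3)$ maps onto a non-abelian free group in such a way that a transvection has image of infinite order \cite{GL}. It therefore has Zariski dense representations of this kind in simple groups of every type. For $n\geqslant 6$ we know of no representation of $\Aut(F_n)$ itself that violates the conclusion of the theorem.

For $\SL_n(\Z)$, the analogue of the factor $U_2$ in Corollary~\ref{tensor} has finite image, because the normal closure of a power of an elementary matrix has finite index \cite{BMS}. For $\Aut(F_n)$, it is not enough that single transvections have finite order: Malestein and Putman \cite{MP} found infinite homological representations with this property. This is why the theorem is stated for transvection subgroups. We do not know whether a representation in which all transvection subgroups have finite image can be infinite when $n$ is large. If it cannot, then Corollary~\ref{tensor} describes the composition factors of $\pi|_\Lambda$ completely, up to finite index.
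\end{rmk}

\end{document}
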